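\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Complete spacelike hypersurfaces of constant scalar curvature]
{A classification of complete spacelike hypersurfaces with constant
negative scalar curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine which entire spacelike hypersurfaces of constant
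negative scalar curvature in the Minkowski space $\R^{n,1}$ are complete, for
every $n$. Completeness is equivalent to the divergence of an explicit
Wiener-type potential of the boundary data at infinity. Together with the
existence theorem of Bayard and Seppi, this classifies the complete spacelike
hypersurfaces of constant negative scalar curvature. No convexity, curvature
bound or regularity at infinity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The completeness problem}
A properly embedded hypersurface of Euclidean space is complete. In the
Minkowski space $\R^{n,1}$ this fails, since a spacelike graph over $\R^n$ can
approach a null hyperplane so quickly that infinity lies at finite distance.
Cheng and Yau \cite{CY76} proved that this never happens when the mean
curvature is constant. Complete hypersurfaces of constant mean curvature were
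then constructed by Treibergs \cite{Tr82} and Choi and Treibergs \cite{CT90},
and classified by Bonsante, Seppi and Smillie \cite{BSS23a}.

For constant scalar curvature there is no such completeness theorem. When
$n=2$, the complete examples of negative curvature are the isometric
embeddings of the hyperbolic plane, whose study goes back to Hano and Nomizu
\cite{HN83}. See also \cite{Li95,GJS06}, which treat the Gauss--Kronecker
curvature in all dimensions. Bonsante, Seppi and Smillie \cite{BSS19}
classified the entire surfaces of curvature $-1$ by their data at infinity and
showed that many of them are incomplete. In \cite{BSS23b} they gave sufficient
conditions for completeness and for incompleteness, with a gap between the two.

In higher dimensions, entire hypersurfaces of constant negative scalar
curvature were constructed by Bayard \cite{Ba06}, and for all possible data at
infinity by Bayard and Seppi \cite{BS24}. Two new difficulties appear when
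$n\geq 3$. The scalar curvature no longer determines the local geometry, so
hyperbolic geometry is not available, and its sign does not imply convexity
pointwise. We know of no previous criterion for completeness in these
dimensions. In this paper we give a necessary and sufficient one. Our main
interest is the case $n\geq3$, but the proof works for all $n\geq 2$.

We write $\R^{n,1}=\{(x,t)\in\R^n\times\R\}$, with metric
$|\mathrm dx|^2-\mathrm dt^2$.

\begin{definition}\label{def: entire}
An \emph{entire hypersurface} is a graph $\Sigma=\{t=f(x)\}$, where
$f\in C^\infty(\R^n)$ and $|Df|<1$. We use the following terminology.
\begin{itemize}
\item The second fundamental form is $\II=D^2f/\sqrt{1-|Df|^2}$, and
$\sigma_k$ is the $k$-th elementary symmetric function of the principal
curvatures. By the Gauss equation, the scalar curvature is $R=-2\sigma_2$.
\item $\Sigma$ is \emph{admissible} if $\sigma_1>0$ and $\sigma_2>0$, and
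\emph{convex} if $\II\geq0$.
\item The \emph{null support function} of $\Sigma$ is
\[
\varphi:\Sph^{n-1}\to\R\cup\{+\infty\},\qquad
\varphi(\theta)=\sup_{x\in\R^n}\bigl(x\cdot\theta-f(x)\bigr).
\]
\end{itemize}
\end{definition}

The function $\varphi$ is lower semicontinuous and bounded below. If $R<0$,
then $\sigma_1^2\geq2\sigma_2>0$, so $\Sigma$ is admissible up to the
reflection $t\mapsto-t$.

\begin{definition}\label{def: potential}
Let $\varphi(\theta_0)<+\infty$. For integers $j\geq0$, consider the annuli
\[
A_j=\Bigl\{\theta\in\Sph^{n-1}:
e^{-j-1}\leq\frac{|\theta-\theta_0|}{|\theta+\theta_0|}\leq e^{-j}\Bigr\}.
\]
For $y\in\theta_0^\perp$, let $\mathcal N(\theta_0,y)$ be the number of
$j\geq 0$ such that $\varphi(\theta)<\varphi(\theta_0)+y\cdot\theta$ for some
$\theta\in A_j$. We define
\[
\mathcal W_\varphi(\theta_0)
=\int_{\theta_0^\perp}\mathcal N(\theta_0,y)\,\beta(y)\dd y,
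\qquad \beta(y)=(1+|y|)^{-\frac{n-2}{2}}e^{-|y|}.
\]
\end{definition}

Thus $\mathcal N(\theta_0,y)$ counts the scales at which $y$ fails to be a
subgradient of $\varphi$ at $\theta_0$. Here is our main result.

\begin{theorem}\label{Thm: main}
Let $\Sigma\subset\R^{n,1}$, $n\geq2$, be an admissible entire hypersurface
with $R\equiv-2$ and null support function $\varphi$. Then $\Sigma$ is
complete if and only if
\begin{equation}\label{Eq: criterion}
\mathcal W_\varphi(\theta_0)=+\infty
\quad\mbox{for every $\theta_0$ with }\varphi(\theta_0)<+\infty.
\end{equation}
\end{theorem}

Each implication needs only a one-sided bound on the scalar curvature.

\begin{proposition}\label{Prop: complete}
A convex entire hypersurface with $R\geq-2$ is complete if
\eqref{Eq: criterion} holds.
\end{proposition}

\begin{proposition}\label{Prop: incomplete}
An admissible entire hypersurface with $R\leq-2$ is incomplete if
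\eqref{Eq: criterion} fails.
\end{proposition}

To apply Proposition \ref{Prop: complete} we need convexity, which comes from
the next statement. Uniqueness was proved in \cite{BSS19} for $n=2$, and in
\cite{BS24} under additional assumptions.

\begin{proposition}\label{Prop: convex}
An admissible entire hypersurface with $R\equiv-2$ is convex, and it is
determined by its null support function.
\end{proposition}

\begin{remark}
By scaling, Theorem \ref{Thm: main} holds for $R\equiv-2\lambda^2$,
$\lambda>0$, with $\beta(y)$ replaced by $\beta(\lambda y)$. For fixed
$\varphi$, completeness can therefore depend on the value of $R$, and it is
preserved when $R$ increases towards zero.
\end{remark}

\subsection{The classification}
A complete connected spacelike immersed hypersurface is an entire graph,
because its projection to $\R^n$ does not decrease lengths and is therefore a
covering. We use the following form of the existence theorem of Bayard and
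Seppi \cite{BS24}: \emph{every lower semicontinuous function
$\Sph^{n-1}\to\R\cup\{+\infty\}$ which is finite at three or more points is
the null support function of an admissible entire hypersurface with
$R\equiv-2$.} In their terminology, these functions correspond to the regular
domains other than wedges. Their theorem is needed only for the existence
assertions in this subsection.

\begin{theorem}\label{Thm: classification}
For every $n\geq2$, the null support function gives a bijection between
\begin{itemize}
\item the complete connected spacelike hypersurfaces of $\R^{n,1}$ with
$R\equiv-2$ and $\sigma_1>0$, and
\item the lower semicontinuous functions
$\varphi:\Sph^{n-1}\to\R\cup\{+\infty\}$ which are finite at three or more
points and satisfy \eqref{Eq: criterion}.
\end{itemize}
All other complete connected spacelike hypersurfaces with $R\equiv-2$ are the
images of these under $t\mapsto-t$.
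\end{theorem}

The conditions in \cite{BSS23b} are phrased in terms of the growth of
$\varphi(\theta)-\varphi(\theta_0)$ as $\alpha=|\theta-\theta_0|\to0$. Roughly
speaking, for $n=2$ a small multiple of $\alpha\log\log(1/\alpha)$ gives
completeness, while $\alpha\log(1/\alpha)$ can give incompleteness. Our
criterion locates the threshold, which turns out to depend on the dimension.

\begin{corollary}\label{Cor: threshold}
Let $\varphi$ be finite, locally Lipschitz on
$\Sph^{n-1}\setminus\{\theta_0\}$, and given near $\theta_0$ by
\[
\varphi(\theta)=\varphi(\theta_0)+\alpha\Bigl(a\log\log\frac1\alpha
+b\log\log\log\frac1\alpha\Bigr),\qquad \alpha=|\theta-\theta_0|,
\]
where $a>0$ and $b\in\R$. Then the corresponding hypersurface with
$R\equiv-2$ is complete if and only if either $a<1$, or $a=1$ and
$b\leq n/2$.
\end{corollary}

\subsection{Sketch of the proofs}
Fix $\theta_0$ and cut $\Sigma$ by the timelike planes parallel to
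$\theta_0$ and to the $t$-axis. These planes are indexed by
$y\in\theta_0^\perp$. Let $h(s,y)$ be the support function of the resulting
curve, where $s$ is the boost parameter. This is a partial Legendre transform,
a classical device for Monge--Amp\`ere equations in two variables. Our main
observation is that it nearly linearizes the scalar curvature equation in
every dimension. If $\Sigma$ is convex and $R\geq-2$, then
\[
\Delta h\leq h,
\]
where $\Delta$ is the flat Laplacian in $(s,y)\in\R^n$. If $R\leq-2$, the
reverse inequality holds up to a cubic error. Since $h$ need not be smooth, we
use these inequalities only through test functions
(see Lemma \ref{Lem: contact}).

The null support planes of $\Sigma$ act as obstacles which force $h$ to be
large on certain sets. As a result, $h$ is bounded below and above by
potentials of these obstacles for the operator $1-\Delta$. The length of the
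curve $\{y=0\}$ is essentially $\int^\infty h(s,0)\dd s$. Integrating the
Green's function of $1-\Delta$ in $s$ produces the weight $\beta$, and hence
$\mathcal W_\varphi(\theta_0)$.

To obtain completeness we also use the fact that an inextendible geodesic of
finite length on a convex entire hypersurface is asymptotic to a null ray. For
surfaces, this is the starting point of \cite{BSS23b}. Finally, Proposition
\ref{Prop: convex} is proved by the convex envelope method of Alvarez, Lasry
and Lions \cite{ALL97}, with Lorentz transformations making up for the lack of
compactness.

\subsection{Organization of the paper}
Section \ref{Sec: setup} introduces the coordinates, the kernel and the basic
curvature computation. Proposition \ref{Prop: complete} is proved in Section
\ref{Sec: complete}, and Proposition \ref{Prop: incomplete} in Section
\ref{Sec: incomplete}. Section \ref{Sec: convex} contains the proof of
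Proposition \ref{Prop: convex} and of the remaining statements above.

\section{Boost coordinates at a null support plane}\label{Sec: setup}

\subsection{The set-up}
Let $\Sigma$ be an entire hypersurface. Since $|Df|<1$, every timelike line
meets $\Sigma$ exactly once, and the supremum defining $\varphi(\theta)$ is
never attained. The closed convex set
\[
\mathcal D=\{(x,t):t\geq x\cdot\theta-\varphi(\theta)
\mbox{ for all }\theta\in\Sph^{n-1}\}
\]
contains $\Sigma$.

Suppose $\varphi(\theta_0)<+\infty$. After a rotation and a translation in
$t$, which do not change $\mathcal W_\varphi(\theta_0)$, we may assume
\begin{equation}\label{Eq: normalization}
\theta_0=e_n\quad\mbox{and}\quad\varphi(e_n)=0.
\end{equation}
Put $d=n-1$, write $x=(y,x_n)$ with $y\in\R^d$, and let $u=t-x_n$ and
$v=t+x_n$. The metric becomes $|\mathrm dy|^2-\mathrm du\,\mathrm dv$, and
$u>0$ on $\Sigma$. For $s\in\R$ define
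\[
T(s)=(\sinh s\;e_n,\cosh s),\qquad E(s)=T'(s),\qquad
\tau_s(X)=-\langle X,T(s)\rangle=\frac{e^su+e^{-s}v}{2}.
\]
Writing $\tau_s'=\partial_s\tau_s$, we have $\partial_s^2\tau_s=\tau_s$ and
\begin{equation}\label{Eq: coordinates}
X=\tau_sT(s)-\tau_s'E(s)+y,\qquad
u=e^{-s}(\tau_s+\tau_s'),\qquad v=e^{s}(\tau_s-\tau_s').
\end{equation}

Every $\theta\neq\pm e_n$ has the form $\theta=(\omega/\cosh s,\tanh s)$ with
$\omega\in\Sph^{d-1}$, and then $|\theta-e_n|/|\theta+e_n|=e^{-s}$. Set
$\psi(s,\omega)=\varphi(\theta)\cosh s$. The inequality
$t\geq x\cdot\theta-\varphi(\theta)$ reads
\begin{equation}\label{Eq: obstacle}
\tau_s\geq y\cdot\omega-\psi(s,\omega).
\end{equation}
For $j\in\mathbf Z$ let
\[
m_j(y)=\sup\{y\cdot\omega-\psi(s,\omega):s\in[j,j+1],\ \omega\in\Sph^{d-1}\}.
\]
Each $m_j$ is either identically $-\infty$, or finite, convex and
$1$-Lipschitz. Definition \ref{def: potential} becomes
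\begin{equation}\label{Eq: series}
\mathcal W_\varphi(\theta_0)=\sum_{j\geq0}\int_{\{m_j>0\}}\beta\dd y.
\end{equation}

For functions of $(s,y)\in\R\times\R^d=\R^n$, we write $D$ for the full
derivative, $\nabla$ for the gradient in $y$, and
$\Delta=\partial_s^2+\Delta_y$. We will use the auxiliary function
\[
Z(s,y)=\cosh\frac s2\,\sum_{i=1}^d\cosh\frac{y_i}2 .
\]
It is positive, proper and convex in $y$, and it satisfies $\Delta Z=Z/2$ and
$|DZ|+|D^2Z|\leq CZ$.

\subsection{Preliminary results}
We first record two facts about symmetric matrices. If $A\leq Q$ and
$\sigma_1(A),\sigma_2(A)>0$, then
\begin{equation}\label{Eq: monotone}
\sigma_2(A)\leq\sigma_2(Q).
\end{equation}
Indeed, $\sigma_1(A)>|A|$, and with $S=Q-A\geq0$ we have
$\sigma_2(Q)=\sigma_2(A)+\tr((\sigma_1(A)I-A)S)+\sigma_2(S)$. Second, it is
classical that
\begin{equation}\label{Eq: concave}
S\longmapsto\sigma_2(S^{-1})^{-1/2}
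=\bigl(\sigma_n(S)/\sigma_{n-2}(S)\bigr)^{1/2}
\end{equation}
is concave on positive definite matrices; see \cite{Tru95}.

\begin{lemma}\label{Lem: levels}
The following hold, with constants independent of $j$.
\begin{itemize}
\item[(i)] For $L\geq0$ we have
$\int_{\{m_j>-L\}}\beta\leq C_L\int_{\{m_j>L\}}\beta$. In particular, the
convergence of $\sum_{j\geq0}\int_{\{m_j>L\}}\beta$ does not depend on
$L\in\R$.
\item[(ii)] If $m_j(0)\leq0$, then
$\int m_j^+\beta\leq C\int_{\{m_j>0\}}\beta$.
\item[(iii)] If $m_j(0)>0$, then
$\int_{\{m_j>0\}}\beta\geq\frac12\int_{\R^d}\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
If $m_j(y)>-L$, then $y\cdot\omega-\psi(s,\omega)>-L$ for some $s\in[j,j+1]$
and some $\omega$. Hence $m_j>L$ on the unit ball centered at
$y+(2L+1)\omega$. As $\log\beta$ is Lipschitz,
\[
\beta(y)\leq C_L\int_{B_{2L+2}(y)\cap\{m_j>L\}}\beta .
\]
Integrating over $\{m_j>-L\}$ gives (i).

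For (ii), convexity shows that $\{m_j>0\}$ meets a ray from the origin either
not at all or in a set $\{r>r_0\}$, on which $m_j\leq r-r_0$. The function
$b(r)=r^{d-1}(1+r)^{-(d-1)/2}e^{-r}$ satisfies
$\int_{r_0}^\infty(r-r_0)b\leq C\int_{r_0}^\infty b$ for all $r_0\geq0$, so
(ii) follows in polar coordinates. In case (iii), the set $\{m_j>0\}$ contains
a half-space whose boundary passes through the origin.
\end{proof}

Let $G$ be the Green's function of $1-\Delta$ on $\R^n$. It is positive and
radial, and $\int G=1$. Fix a radial function $\chi\in C_c^\infty(\R^n)$ with
$\chi\geq0$ and $\int\chi=1$, and put $k=G*\chi$. The notation $\asymp$ means
that two quantities are comparable up to positive constants.

\begin{lemma}\label{Lem: kernel}
The function $k$ is smooth, positive and radial. It satisfies
\[
\Delta k\leq k,\qquad |Dk|+|D^2k|\leq Ck,\qquad k\leq CG,\qquad
k(s,y)\leq Ce^{-(|s|+|y|)/2},
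\]
and
\[
\int_\R k(s,y)\dd s\asymp\beta(y),\qquad
\int_{\R^d}k(s,y)\dd y\asymp e^{-|s|}.
\]
\end{lemma}

\begin{proof}
We have $k-\Delta k=\chi$. By the standard asymptotics of Bessel kernels
(see \cite[Section 1.2]{AH96}), for $|z|\geq1$ we have
$G(z)\asymp|z|^{-(n-1)/2}e^{-|z|}$ and $|DG|+|D^2G|\leq CG$. This gives the
pointwise bounds for large $|z|$, and on a compact set they follow from
positivity. The marginals $\int G\dd s$ and $\int G\dd y$ are the Green's
functions of $1-\Delta$ on $\R^d$ and on $\R$. The marginals of $k$ are
mollifications of these, so the same asymptotics give the last two estimates.
\end{proof}

The next lemma is the usual comparison with hyperboloids; compare
\cite{BSS19,BSS23a}. It does not use \eqref{Eq: normalization}.

\begin{lemma}\label{Lem: hyperboloid}
Let $\Sigma$ be admissible with $\sigma_2\geq1$. If $p\in\mathcal D$,
$X\in\Sigma$ and $X-p$ is future timelike, then its Lorentzian length is at
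most $n$.
\end{lemma}

\begin{proof}
Moving $p=(x',t')$ slightly upwards, we may assume
$t'>x'\cdot\theta-\varphi(\theta)$ for all $\theta$. We claim that
$K=\{x:f(x)\geq t'+|x-x'|\}$ is compact. Otherwise there are $x_i\in K$ with
$|x_i|\to\infty$ and $x_i/|x_i|\to\theta$. For every $x$ we then have
\[
f(x)\geq t'+|x_i-x'|-|x_i-x|\longrightarrow t'+(x-x')\cdot\theta .
\]
So $\varphi(\theta)\leq x'\cdot\theta-t'$, which is a contradiction.

Hence the Lorentzian distance from $p$ attains a positive maximum $r$ on the
graph over $K$. At a maximum point, $\Sigma$ touches the hyperboloid
$t=t'+\sqrt{r^2+|x-x'|^2}$ from below. There $0<\sigma_1\leq n/r$, and so
$1\leq\sigma_2\leq n^2/(2r^2)$.
\end{proof}

\subsection{Curvature at a contact point}
Let $\zeta$ be a smooth function on an open subset of $\R^n$, and consider
\begin{equation}\label{Eq: Phi}
\Phi(X,s)=\tau_s(X)-\zeta(s,y(X)),\qquad (X,s)\in\Sigma\times\R .
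\end{equation}

\begin{lemma}\label{Lem: contact}
Let $(X_0,s_0)$ be a critical point of $\Phi$. With all quantities evaluated
there, put $\rho=\partial_s^2\Phi=\tau_{s_0}(X_0)-\partial_s^2\zeta$.
\begin{itemize}
\item[(i)] Suppose that $\Sigma$ is convex with $\sigma_2\leq1$, and that
$(X_0,s_0)$ is a local minimum of $\Phi$. Then
$\Delta\zeta\leq\tau_{s_0}(X_0)$.
\item[(ii)] Suppose that $\Sigma$ is admissible with $\sigma_2\geq1$, and that
$\rho>0$. Let $s(X)$ be the local solution of $\partial_s\Phi=0$ with
$s(X_0)=s_0$, and suppose that $X\mapsto\Phi(X,s(X))$ has a local maximum at
$X_0$. If $|D\zeta|+|D^2\zeta|\leq\vartheta\leq\vartheta_0$, then
\[
\rho\leq\Delta_y\zeta+C\vartheta^3 .
\]
Here $\vartheta_0\in(0,\frac12]$ and $C$ depend only on $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $T=T(s_0)$ and $E=E(s_0)$. The ambient differential of
$\Phi(\cdot,s_0)$ at $X_0$ is $-\langle\cdot,T+\nabla\zeta\rangle$. Therefore
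the tangent vectors of $\Sigma$ at $X_0$ are
\[
V=(\nabla\zeta\cdot Y)\,T+aE+Y,\qquad (a,Y)\in\R\times\R^d .
\]
The induced metric is $a^2+\gamma(Y,Y)$, where
$\gamma(Y,Y)=|Y|^2-(\nabla\zeta\cdot Y)^2$. In particular $|\nabla\zeta|<1$,
and the future unit normal is $(T+\nabla\zeta)/W$ with
$W=\sqrt{1-|\nabla\zeta|^2}$. Put $b=\nabla\partial_s\zeta$ and
$B=\nabla^2\zeta$. The Hessian of $\Phi$ in the direction $(V,c)$ equals
\begin{equation}\label{Eq: Hessian}
W\,\II(V,V)-B(Y,Y)-2c\,(a+b\cdot Y)+\rho c^2 .
\end{equation}
When $\rho>0$, its minimum over $c$ is $W\,\II-Q_{\rho,b,B}$, where
\[
Q_{\rho,b,B}(V,V)=\rho^{-1}(a+b\cdot Y)^2+B(Y,Y).
\]
This form differs from $B$ by a form of rank one. Hence, with respect to the
induced metric,
\begin{equation}\label{Eq: sigma2}
\sigma_2(Q_{\rho,b,B})=\sigma_2^\gamma(B)
+\rho^{-1}\Bigl((1+|b|_\gamma^2)\tr_\gamma B-B(b^\sharp,b^\sharp)\Bigr),
\end{equation}
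where $b^\sharp$ is the $\gamma$-dual of $b$.

(i) The form \eqref{Eq: Hessian} is nonnegative. Taking $Y=0$ shows that
$\rho>0$, and thus $W\,\II\geq Q_{\rho,b,B}$. Completing the square in $a$, we
can write $W\,\II=Q_{\rho',b',B'}$ with $0<\rho'\leq\rho$. Minimizing over $a$
gives $B'\geq B$, and also $B'\geq0$ because $\II\geq0$. Consequently
$\sigma_2^\gamma(B')\geq0$ and
$|b'|_\gamma^2\tr_\gamma B'\geq B'(b'^\sharp,b'^\sharp)$. Since
$\gamma\leq I$, formula \eqref{Eq: sigma2} yields
\[
1\geq W^2\sigma_2\geq\frac{\tr_\gamma B'}{\rho'}
\geq\frac{\tr B'}{\rho}\geq\frac{\Delta_y\zeta}{\rho}.
\]
This is the claim.

(ii) The Hessian of $\Phi(X,s(X))$ at $X_0$ is $W\,\II-Q_{\rho,b,B}$, so
$W\,\II\leq Q_{\rho,b,B}$. By \eqref{Eq: monotone} and \eqref{Eq: sigma2},
\[
(1-\vartheta^2)\rho\leq\rho\,\sigma_2(Q_{\rho,b,B})
\leq C\vartheta^2\rho+\Delta_y\zeta+C\vartheta^3 .
\]
If $\vartheta_0$ is small, this first gives $\rho\leq C\vartheta$, and then
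the asserted inequality.
\end{proof}

\section{Completeness from a divergent potential}\label{Sec: complete}

In this section $\Sigma$ is a convex entire hypersurface with
$\sigma_2\leq1$.

\subsection{Geodesics of finite length}

\begin{lemma}\label{Lem: geodesic}
Suppose that $\Sigma$ is incomplete. Then there is $\theta_0$ with
$\varphi(\theta_0)<+\infty$ such that the following holds under the
normalization \eqref{Eq: normalization}. There are $s_*\in\R$ and points
$X_s\in\Sigma$, $s\geq s_*$, for which $y(X_s)$ is bounded and
$s\mapsto\tau_s(X_s)$ is integrable on $[s_*,\infty)$.
\end{lemma}

\begin{proof}
By the Hopf--Rinow theorem there is a unit-speed geodesic
$X:[0,L)\to\Sigma$, with $L<\infty$, which leaves every compact set. We have
$\ddot X=\II(\dot X,\dot X)N$, where $N$ is the future unit normal. By
convexity $\ddot X$ is future timelike or zero. In particular $\dot t$ is
nondecreasing. Since $|\dot x|^2=1+\dot t^2$ and $X$ is unbounded,
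$\dot t\to+\infty$.

Choose $r_i\to L$ such that $\dot X(r_i)/\dot t(r_i)$ converges. The limit is
a null vector $(\theta_0,1)$, and we may assume $\theta_0=e_n$. For $r<r_i$,
the difference of the unit spacelike vectors $\dot X(r_i)$ and $\dot X(r)$ is
timelike or zero, so $\langle\dot X(r_i),\dot X(r)\rangle\geq1$. Dividing by
$\dot t(r_i)$ and passing to the limit, we find $\dot u\leq0$ along the
geodesic. Moreover, $u$ and $v$ are convex functions of $r$. It follows that
$u$ has a finite limit $u_\infty$ and that $\dot v=2\dot t-\dot u\to+\infty$.
Choose $r_*$ with $\dot v>0$ on $[r_*,L)$. On this interval
\begin{equation}\label{Eq: unit speed}
0\leq|\dot y|^2=1+\dot u\dot v\leq1 .
\end{equation}
Hence $y$ is bounded, and $v\to+\infty$.

If a point $X'\in\Sigma$ had $u(X')<u_\infty$, then $X(r)-X'$ would be
timelike for $r$ near $L$, which is impossible. So
$\varphi(e_n)=-\inf_\Sigma u=-u_\infty$ is finite, and we normalize
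$u_\infty=0$. Along the geodesic $u$ is then positive, convex and
nonincreasing, with limit $0$. Thus $\dot u<0$.

On $[r_*,L)$ write $\dot u=-\lambda e^{-\varsigma}$ and
$\dot v=\lambda e^{\varsigma}$. By \eqref{Eq: unit speed} we have
$0<\lambda\leq1$. The function $\varsigma$ is continuous and nondecreasing,
and it tends to $+\infty$. For $s\geq s_*:=\varsigma(r_*)$, choose $r$ with
$\varsigma(r)=s$ and put $X_s=X(r)$. Integrating $\dot u$ from $r$ to $L$ and
$\dot v$ from $r_*$ to $r$, we get
\[
\tau_s(X_s)=\frac12e^{-s}v(X(r_*))
+\frac12\int_{r_*}^Le^{-|s-\varsigma(r')|}\lambda(r')\dd r' .
\]
The right-hand side is integrable on $[s_*,\infty)$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{Lem: lower}
Assume \eqref{Eq: normalization}. There are $s_1\in\R$, an integer
$j_0\geq0$ and $C>0$ such that, with
\[
F=\bigcup_{j\geq j_0}\,[j,j+1]\times\{y:m_j(y)\geq2,\ |y|\leq j\},
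\]
we have
\[
\tau_s(X)\geq\frac14(G*1_F)(s,y)-Ce^{-s}(1+|y|)
\]
for all $X\in\Sigma$ and $s\geq s_1$, where $y=y(X)$.
\end{lemma}

\begin{proof}
By convexity $\Sigma$ lies above any one of its tangent hyperplanes. So there
are $s_1\in\R$ and an affine function $\ell_0$ such that
$\tau_{s_1}\geq\ell_0(y)$ on $\Sigma$. The function
$\ell(s,y)=e^{s_1-s}\ell_0(y)$ satisfies $\Delta\ell=\ell$. Define
\begin{equation}\label{Eq: Theta}
\Theta(X,s):=\tau_s(X)-\ell(s,y)
=e^{s_1-s}\bigl(\tau_{s_1}(X)-\ell_0(y)\bigr)+e^{s_1}\sinh(s-s_1)\,u(X).
\end{equation}
For $X\in\Sigma$ and $s\geq s_1$ both terms on the right are nonnegative.
Hence $\Theta\geq0$, and
\[
\Theta(X,s)\geq\tfrac14\Theta(X,s')
\quad\mbox{if }s,s'\geq s_1+1\mbox{ and }|s-s'|\leq1 .
\]
Choose $j_0\geq\max\{s_1+1,0\}$ so that $|\ell|\leq1$ on
$[j,j+1]\times\{|y|\leq j\}$ for all $j\geq j_0$. By \eqref{Eq: obstacle},
$\max_{s'\in[j,j+1]}\tau_{s'}(X)\geq m_j(y)$. Therefore
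\begin{equation}\label{Eq: on F}
\Theta(X,s)\geq\tfrac14\quad\mbox{whenever }(s,y(X))\in F .
\end{equation}

The set $F$ is closed. The function $\mathcal G=G*1_F$ is continuous with
values in $[0,1]$, and outside $F$ it is smooth with
$\Delta\mathcal G=\mathcal G$. For $\varepsilon>0$ let
\[
\zeta=\ell+\tfrac14(\mathcal G-e^{s_1-s})-\varepsilon Z,
\quad\mbox{so that}\quad
\Phi=\Theta-\tfrac14\mathcal G+\tfrac14e^{s_1-s}+\varepsilon Z .
\]
It suffices to prove that $\Phi\geq0$ on $\Sigma\times[s_1,\infty)$ and to let
$\varepsilon\to0$.

For $\eta>0$, the subset $\{\Phi\leq-\eta\}$ of $\Sigma\times[s_1,\infty)$ is
compact. Indeed, on this set $\varepsilon Z\leq\frac14$,
$e^{s_1-s}\leq1-4\eta$ and $\Theta\leq\frac14$. So $(s,y)$ is bounded and $s$
stays away from $s_1$. By \eqref{Eq: Theta}, $u$ and $\tau_{s_1}$ are bounded,
and then so is $v$.

Thus, if $\Phi$ is negative somewhere, it attains a negative minimum. At the
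minimum point $s>s_1$, and $(s,y)\notin F$ by \eqref{Eq: on F}. Lemma
\ref{Lem: contact}(i) gives $\Delta\zeta\leq\tau_s<\zeta$ there. But outside
$F$ we have $\Delta\zeta=\zeta+\varepsilon Z/2>\zeta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: complete}]
Suppose that $\Sigma$ is incomplete, and take $\theta_0$ and $X_s$ from Lemma
\ref{Lem: geodesic}. Since $k\leq CG$, $\log k$ is Lipschitz and $y(X_s)$ is
bounded, we have
\[
(k*1_F)(s,0)\leq C\,(G*1_F)(s,y(X_s)).
\]
By Lemma \ref{Lem: lower}, the function $(k*1_F)(\cdot,0)$ is therefore
integrable on $[s_2,\infty)$, where $s_2=\max\{s_1,s_*\}$. For $s'\geq s_2$,
Lemma \ref{Lem: kernel} gives
\[
\int_{s_2}^\infty k(s-s',y)\dd s\geq\frac12\int_\R k(s,y)\dd s\geq c\beta(y).
\]
Hence $\sum_{j\geq0}\int_{\{m_j\geq2,\ |y|\leq j\}}\beta<\infty$. Since
$\sum_{j\geq0}\int_{\{|y|>j\}}\beta<\infty$, Lemma \ref{Lem: levels}(i) and
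\eqref{Eq: series} show that $\mathcal W_\varphi(\theta_0)<\infty$. So
\eqref{Eq: criterion} fails.
\end{proof}

\section{Incompleteness from a finite potential}\label{Sec: incomplete}

In this section $\Sigma$ is admissible with $\sigma_2\geq1$, the normalization
\eqref{Eq: normalization} holds, and $\mathcal W_\varphi(e_n)<\infty$.

Translating $\Sigma$ by $-c\,(e_n,1)$ adds $c(1-\theta\cdot e_n)$ to
$\varphi$, and adds $ce^{-s}$ to $\psi$. For $j\geq0$ this changes $m_j$ by at
most $|c|$. By Lemma \ref{Lem: levels}(i), the series \eqref{Eq: series} stays
convergent. We may therefore also assume
\begin{equation}\label{Eq: hemisphere}
\varphi(\theta)\geq0\quad\mbox{whenever }\theta\cdot e_n\leq0 .
\end{equation}

\subsection{Construction of the potential}

\begin{lemma}\label{Lem: w}
There is a smooth function $w\geq0$ on $\R^n$ with the following properties.
\begin{itemize}
\item[(i)] $w$ is convex in $y$, $\Delta w\leq w$ and $|Dw|+|D^2w|\leq Cw$.
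\item[(ii)] $\sum_{i\geq0}w(i,0)<\infty$.
\item[(iii)] There is $M_1$ such that $\tau_s(X)\leq M_1$ whenever
$X\in\Sigma$, $w(s,y(X))\leq1$ and $|\tau_s'(X)|\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $m_j(0)\leq0$ for $j<0$ by \eqref{Eq: hemisphere}, and for all large
$j$ by Lemma \ref{Lem: levels}(iii). Hence $m_j^+(y)\leq|y|+C$ uniformly in
$j\in\mathbf Z$. Define
\[
w(s,y)=\sum_{j\in\mathbf Z}\int_{\R^d}k(s-j,y')\,m_j^+(y-y')\dd y' .
\]
The series converges locally uniformly with all derivatives, since $k$ and its
derivatives decay exponentially. Property (i) follows from Lemma
\ref{Lem: kernel} and the convexity of $m_j^+$.

The terms with $j<0$ contribute at most
$C\sum_{i\geq0>j}e^{-(i-j)/2}<\infty$ to the sum in (ii). As $\log k$ is
Lipschitz, $\sum_ik(i-j,y')\leq C\beta(y')$. So the terms with $j\geq0$
contribute at most $C\sum_{j\geq0}\int m_j^+\beta$. This is finite by
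\eqref{Eq: series} and Lemma \ref{Lem: levels}(ii), which applies to all but
finitely many $j$.

For (iii), note that $k$ is even in $y'$. Jensen's inequality and Lemma
\ref{Lem: kernel} give
\[
w(s,y)\geq c\,e^{-|s-j|}\,m_j^+(y)\quad\mbox{for all }j .
\]
Suppose that $w(s,y)\leq1$, and put $p=MT(s)+y$ with $M=2e/c$. For
$s'\in[j,j+1]$ we have
\[
\tau_{s'}(p)=M\cosh(s-s')\geq c^{-1}e^{|s-j|}\geq m_j(y).
\]
So $p$ satisfies all the inequalities \eqref{Eq: obstacle}. It also satisfies
those for $\theta=\pm e_n$, because $u(p),v(p)>0$ and
$\varphi(\pm e_n)\geq0$. Thus $p\in\mathcal D$. If $X\in\Sigma$ and $y(X)=y$,
then by \eqref{Eq: coordinates}
\[
X-p=(\tau_s(X)-M)\,T(s)-\tau_s'(X)\,E(s).
\]
When $|\tau_s'(X)|\leq1$, Lemma \ref{Lem: hyperboloid} forces
$\tau_s(X)\leq M_1:=M+n+1$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{Lem: upper}
Put $a_i=w(i,0)+2^{-i}$. There is $C>0$ such that for every large integer $i$
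there is a point $X_i\in\Sigma$ with
\[
y(X_i)=0,\qquad u(X_i)\leq Ce^{-i}a_i,\qquad v(X_i)\leq Ce^{i}a_i .
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$ let $w_\varepsilon=w+\varepsilon Z$. This function is
positive and proper, and it satisfies Lemma \ref{Lem: w}(i) with a constant
independent of $\varepsilon$. In particular
$\partial_s^2w_\varepsilon\leq\Delta w_\varepsilon\leq w_\varepsilon$. For
constants $\delta,\Lambda>0$ define
\[
\zeta=\delta\log(1+\Lambda w_\varepsilon),\qquad
q=\frac{\Lambda w_\varepsilon}{1+\Lambda w_\varepsilon}\in(0,1).
\]
Then
\[
D\zeta=\delta q\,\frac{Dw_\varepsilon}{w_\varepsilon},\qquad
D^2\zeta=\delta q\,\frac{D^2w_\varepsilon}{w_\varepsilon}
-\delta q^2\,\frac{Dw_\varepsilon\otimes Dw_\varepsilon}{w_\varepsilon^2}.
\]
So $\Delta\zeta\leq\delta q$ and $\partial_s^2\zeta\leq\delta q$, while
$\zeta=-\delta\log(1-q)\geq\delta q+\delta q^2/2$. We obtain
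\begin{equation}\label{Eq: barrier}
|D\zeta|+|D^2\zeta|\leq C_1\delta q,\qquad
\zeta-\Delta\zeta\geq\frac{\delta q^2}2,\qquad
\zeta-\partial_s^2\zeta>0,
\end{equation}
where $C_1$ does not depend on $\varepsilon$, $\delta$ or $\Lambda$. With
$\vartheta_0$ and $C$ from Lemma \ref{Lem: contact}(ii), fix $\delta$ so that
\[
C_1\delta\leq\vartheta_0\quad\mbox{and}\quad CC_1^3\delta^2<\tfrac12 .
\]
Then fix $\Lambda$ so that $\delta\log(1+\Lambda)>M_1$. Both choices are
independent of $\varepsilon$.

Let $\Phi$ be given by \eqref{Eq: Phi}. We claim that
\[
\mathcal A=\{(X,s)\in\Sigma\times\R:\ w_\varepsilon(s,y(X))\leq1,\
\Phi\geq0,\ \partial_s\Phi=0\}
\]
is empty. On $\mathcal A$, the pair $(s,y)$ is bounded and
$|\tau_s'|=|\partial_s\zeta|\leq1$. Lemma \ref{Lem: w}(iii) then gives
$0\leq\zeta\leq\tau_s\leq M_1$. By \eqref{Eq: coordinates} the set
$\mathcal A$ is compact, and by the choice of $\Lambda$ we have
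$w_\varepsilon<1$ on it.

Suppose $\mathcal A\neq\emptyset$, and let $(X_0,s_0)$ maximize $\Phi$ on
$\mathcal A$. At this point
$\rho=\partial_s^2\Phi=\Phi+\zeta-\partial_s^2\zeta>0$, so the equation
$\partial_s\Phi=0$ defines a function $s(X)$ near $X_0$. For $X$ near $X_0$,
either $(X,s(X))\in\mathcal A$ or $\Phi(X,s(X))<0$. Hence $\Phi(X,s(X))$ has a
local maximum at $X_0$, and $(X_0,s_0)$ is a critical point of $\Phi$. Lemma
\ref{Lem: contact}(ii) and \eqref{Eq: barrier} now give
\[
\frac{\delta q^2}2\leq\Phi+\zeta-\Delta\zeta=\rho-\Delta_y\zeta
\leq C(C_1\delta q)^3<\frac{\delta q^2}2 .
\]
This contradiction proves the claim.

Let $i$ be so large that $a_i\leq1$, and choose $\varepsilon$ with
$w_\varepsilon(i,0)=a_i$. The timelike line
$\{y=0,\ \tau_i'=\partial_s\zeta(i,0)\}$ meets $\Sigma$ in a point $X_i$.
Since $(X_i,i)\notin\mathcal A$, we must have $\Phi(X_i,i)<0$. Therefore
\[
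\tau_i(X_i)<\zeta(i,0)\leq\delta\Lambda a_i,\qquad
|\tau_i'(X_i)|\leq C_1\delta\Lambda a_i ,
\]
and \eqref{Eq: coordinates} gives the bounds for $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: incomplete}]
Parametrize the curve $\Sigma\cap\{y=0\}$ by $x_n\in\R$. Along it, $u$ is
positive and decreasing, while $v$ is increasing and tends to $+\infty$. Let
$X_i$ be the points from Lemma \ref{Lem: upper}. Since $u(X_i)\to0$, we have
$x_n(X_i)\to+\infty$. In particular $v(X_i)\geq0$ for large $i$.

If $i$ is large and $x_n(X_i)\leq x_n(X_{i+1})$, the Cauchy--Schwarz
inequality bounds the length of the arc from $X_i$ to $X_{i+1}$ by
\[
\int\sqrt{-\mathrm du\,\mathrm dv}\leq\sqrt{u(X_i)\,v(X_{i+1})}
\leq C(a_i+a_{i+1}).
\]
These arcs cover all points of the curve with $x_n$ large, and
$\sum a_i<\infty$ by Lemma \ref{Lem: w}(ii). Hence $\Sigma$ contains a
divergent curve of finite length.
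\end{proof}

\section{Convexity and proof of the main theorems}\label{Sec: convex}

\subsection{Comparison with a convex envelope}

\begin{lemma}\label{Lem: comparison}
Let $\Sigma=\{t=f(x)\}$ and $\hat\Sigma=\{t=\hat f(x)\}$ be admissible entire
hypersurfaces with $\sigma_2\equiv1$ and the same null support function. Then
\[
f\Bigl(\sum\lambda_ix_i\Bigr)\leq\sum\lambda_i\hat f(x_i)
\]
for every convex combination $\sum\lambda_ix_i$.
\end{lemma}

\begin{proof}
Suppose not. Let $m>0$ be the supremum of the Lorentzian lengths of the future
timelike vectors $X-p$, where $X\in\Sigma$ and $p$ lies in the convex hull of
$\hat\Sigma$. This convex hull is contained in $\mathcal D$, so $m\leq n$ by
Lemma \ref{Lem: hyperboloid}. Put $\mu=m/2$.

\smallskip
\emph{Step 1: approximate maxima.} Given $\delta\in(0,m)$, choose such a
vector $X-p$ of length greater than $m-\delta$. Apply a Lorentz transformation
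preserving the time orientation which makes it vertical. Both hypersurfaces
remain entire graphs, and we keep the notation $f,\hat f$. For every $x$ and
every convex combination, with $z=x-\sum\lambda_ix_i$, the definition of $m$
gives
\[
f(x)-\sum\lambda_i\hat f(x_i)\leq\sqrt{m^2+|z|^2}\leq m+\frac{|z|^2}{2m}.
\]
For $\varepsilon\in(0,\delta)$ put
$\hat f_\varepsilon=\hat f+\varepsilon|\cdot|^2$. Then
\begin{equation}\label{Eq: Psi}
\Psi:=f(x)-\sum\lambda_i\hat f_\varepsilon(x_i)-m-\frac{|z|^2}m
\leq-\frac{|z|^2}{2m}-\varepsilon\sum\lambda_i|x_i|^2 .
\end{equation}
Testing with $X$ and $p$, we see that $\sup\Psi\geq-2\delta$ if $\varepsilon$
is small. Fix such an $\varepsilon$.

The function $\hat f_\varepsilon$ is superlinear. Hence the value of its
convex envelope at any point $\bar x$ is attained by a convex combination of
$n+1$ points with positive weights, repetitions being allowed. At these points
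$\hat f_\varepsilon$ has a supporting affine function. By \eqref{Eq: Psi},
the maximization of $\Psi$ in $(x,\bar x)$ is coercive. So $\Psi$ attains its
maximum at a configuration with $\lambda_0,\dots,\lambda_n>0$ and
\[
S_i:=D^2\hat f(x_i)+2\varepsilon I\geq0 .
\]
At this configuration, \eqref{Eq: Psi} and the first derivative test give
\begin{equation}\label{Eq: first order}
|z|^2\leq4m\delta,\qquad\lambda_i|\varepsilon x_i|^2\leq2\delta^2,\qquad
Df(x)=D\hat f(x_i)+2\varepsilon x_i=\frac z\mu .
\end{equation}

Let $P_i=S_i(I+\mu S_i)^{-1}$, so that $0\leq P_i\leq\mu^{-1}I$. Given vectors
$\xi_i$, put $\xi=\sum\lambda_i\xi_i$ and $\xi_i'=(I+\mu S_i)^{-1}\xi_i$. We
vary $x$ in the direction $\xi$ and each $x_i$ in the direction $\xi_i'$. The
second derivative test and Jensen's inequality yield
\begin{equation}\label{Eq: second order}
D^2f(x)(\xi,\xi)
\leq\sum\lambda_i\Bigl(S_i(\xi_i',\xi_i')+\mu^{-1}|\xi_i-\xi_i'|^2\Bigr)
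=\sum\lambda_iP_i(\xi_i,\xi_i).
\end{equation}

\smallskip
\emph{Step 2: passage to the limit.} Let $\delta\to0$. Then $Df(x)\to0$ by
\eqref{Eq: first order}, and $D^2f(x)\leq\mu^{-1}I$ by
\eqref{Eq: second order}. Since $\sigma_1>0$, the matrices $D^2f(x)$ stay
bounded. Along a subsequence we have
\[
D^2f(x)\to A,\qquad\lambda_i\to\bar\lambda_i,\qquad P_i\to\bar P_i,
\]
where $\sigma_2(A)=1$ and $\sigma_1(A)>0$. From now on we keep only the
indices with $\bar\lambda_i>0$. By \eqref{Eq: second order},
\begin{equation}\label{Eq: limit}
A(\xi,\xi)\leq\sum\bar\lambda_i\bar P_i(\xi_i,\xi_i)
\quad\mbox{whenever }\xi=\sum\bar\lambda_i\xi_i .
\end{equation}

We claim that $\sigma_2(\bar P_i)<1$. By \eqref{Eq: first order} we have
$D\hat f(x_i)\to0$. Let $\kappa_1\geq\dots\geq\kappa_n$ be the principal
curvatures of $\hat\Sigma$ over $x_i$. By the min-max principle, the
eigenvalues of $S_i$ are $(1+o(1))\kappa_l+2\varepsilon$. In particular
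$\kappa_n\geq-3\varepsilon$ for small $\delta$. After passing to a further
subsequence, there are two cases.
\begin{itemize}
\item If $\kappa_1$ stays bounded, then $\kappa_l\to\bar\kappa_l\geq0$ with
$\sigma_2(\bar\kappa)=1$. The eigenvalues of $\bar P_i$ are
$\bar\kappa_l/(1+\mu\bar\kappa_l)$, so $\sigma_2(\bar P_i)<1$.
\item If $\kappa_1\to\infty$, then
$1=\sigma_2(\kappa)\geq\kappa_1\kappa_2-C\varepsilon\kappa_1$ shows that
$\kappa_l\to0$ for $l\geq2$. So $\bar P_i$ has rank one, and
$\sigma_2(\bar P_i)=0$.
\end{itemize}

Adding a small multiple of $I$, we may assume that each $\bar P_i$ is positive
definite, while keeping \eqref{Eq: limit} and $\sigma_2(\bar P_i)<1$. Let
$Q=(\sum\bar\lambda_i\bar P_i^{-1})^{-1}$. The choice
$\xi_i=\bar P_i^{-1}Q\xi$ in \eqref{Eq: limit} gives $A\leq Q$, and the
concavity of \eqref{Eq: concave} gives $\sigma_2(Q)<1$. Since
$\sigma_2(A)=1$, this contradicts \eqref{Eq: monotone}.
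\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: convex}]
Lemma \ref{Lem: comparison} with $\hat\Sigma=\Sigma$ says that $f$ is convex.
For two hypersurfaces with the same null support function, it gives
$f\leq\hat f$, and by symmetry $f=\hat f$.
\end{proof}

\subsection{The criterion and the classification}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
By Proposition \ref{Prop: convex}, $\Sigma$ is convex. The two implications
are then Propositions \ref{Prop: complete} and \ref{Prop: incomplete}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: classification}]
Let $\Sigma$ be an admissible entire hypersurface with $R\equiv-2$. Suppose
that $\varphi$ is finite at no more than two points. Then $\varphi$ is
unchanged by the translations orthogonal to the corresponding null vectors
$(\theta,1)$, and these translations form a space of dimension at least $n-1$.
By Proposition \ref{Prop: convex} they preserve $\Sigma$. So $\II$ has rank at
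most one, which contradicts $\sigma_2=1$.

Together with Theorem \ref{Thm: main}, this shows that the map in the
statement is well defined. It is injective by Proposition \ref{Prop: convex},
and surjective by \cite{BS24} and Theorem \ref{Thm: main}. The last assertion
holds because $\sigma_1$ has no zeros.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: threshold}]
At a point near which $\varphi$ is Lipschitz, the function $\psi$ is bounded
for large $s$. So the sets $\{m_j>0\}$ contain the complement of a fixed ball
for large $j$, and \eqref{Eq: series} diverges.

At $\theta_0$ we have $\alpha\cosh s=1+O(e^{-2s})$ and
$\log(1/\alpha)=s+O(1)$. Hence $\psi=a\log s+b\log\log s+o(1)$, and $\psi$
does not depend on $\omega$ for large $s$. It follows that
$\{m_j>0\}=\{|y|>r_j\}$ with $r_j=a\log j+b\log\log j+o(1)$, and
\[
\int_{\{m_j>0\}}\beta\asymp r_j^{\frac{n-2}2}e^{-r_j}
\asymp j^{-a}(\log j)^{\frac{n-2}2-b}.
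\]
The sum over $j$ diverges exactly when $a<1$, or $a=1$ and $b\leq n/2$. Now
apply Theorem \ref{Thm: main}.
\end{proof}

\end{document}
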